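\documentclass[12pt,a4paper,oneside]{book}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm,a4wide}

\newtheorem{thm}{Theorem}[chapter]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{chapter}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathrm{Vol}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\mathfrak{g}}
\renewcommand{\bibname}{References}

\title{Homogeneous Forms Inequalities\\ in Polynomially Many Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}

Let $F(\bm x)$ be a real form of degree $d$ in $n$ variables. Consider the inequality
$$|F(\bm x)-\xi|\le T^{d-\alpha}$$
in integer vectors $\bm x$ of size at most $T$. When $F$ has no additive structure, the differencing methods used to count its solutions need a number of variables exponential in $\alpha$. Polynomial bounds are obtained here in the following situations.

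\begin{itemize}
\item For a fixed nonsingular form, the number of solutions is asymptotic to the volume at almost every level $\xi$ once $n$ and $d$ exceed $\alpha(\alpha+1)/2$ (for integral $\alpha$). For large $d$, polynomially many variables suffice in the whole range $\alpha\le d^{1-\eps}$. For a sum of two forms in separate variables, the expected lower bound holds at every level.

\item If $n>d(d+1)/2$ and $F$ has a nonsingular real zero, then $F\circ\g$ takes a dense set of values on $\Z^n$ for almost every $\g$ on any Zariski dense analytic curve of $SL_n(\R)$. For nonsingular $F$, the same holds along a general one--parameter group of transvections. These are quantitative Oppenheim theorems for forms of arbitrary degree with a single random parameter.

\item Both results follow from an equidistribution theorem for the values of an arbitrary analytic function at rational points. It requires the number of variables that Vinogradov's mean value theorem requires in the additive case.
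\end{itemize}

\tableofcontents

\chapter*{Notations}

\paragraph{Notations in Euclidean spaces.} Vectors are written in bold. The Euclidean norm is $\|\cdot\|$, the closed ball of radius $T$ about the origin of $\R^n$ is $B_n(T)$, and Lebesgue measure is $\V_n$.

\paragraph{Algebraic notations.} Put $\N_0=\{0,1,2,\dots\}$. For $\bm\mu\in\N_0^L$, the symbols $|\bm\mu|$, $\bm\mu!$ and $\bm s^{\bm\mu}$ have their usual meaning. If $Y$ is a matrix with columns $\bm y_1,\dots,\bm y_L\in\R^n$, then $\partial_Y^{\bm\mu}=\prod_i(\bm y_i\cdot\nabla)^{\mu_i}$.

\paragraph{Analytic notations.} Put $x_+=\max\{x,0\}$ and $\e(x)=\exp(2i\pi x)$. The \emph{spectrum} of a function is the support of its Fourier transform. Constants implied by $O$ and $\ll$ may depend on the fixed data (dimensions, forms, compact sets, exponents), but never on $T$, on the level $\xi$ in Theorem~\ref{levels} and Corollary~\ref{split}, or on a test function.

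\chapter{Introduction}

\section{The General Setup}

Let $F(\bm x)$ be a real form of degree $d\ge2$ in $n\ge2$ variables. Its \emph{Birch rank} is
$$\mathfrak B(F)=n-\dim\{\bm x\in\C^n:\nabla F(\bm x)=\bm 0\},$$
so that $\mathfrak B(F)=n$ when $F$ is nonsingular. The sets $K\subset\R^n$ considered below satisfy
\begin{quote}
$(\mathcal H)$: \emph{$K$ is compact, and the points within distance $r\le1$ of its boundary fill a volume $O(r)$.}
\end{quote}
Convex bodies and compact semialgebraic sets are examples. For $T\ge1$, $\alpha>0$ and $\xi\in\R$, define
\begin{align*}
\mathcal S_F(K,T,\alpha,\xi)&=\{\bm x\in T\cdot K:\ |F(\bm x)-\xi|\le T^{d-\alpha}\},\\
\mathcal N_F(K,T,\alpha,\xi)&=\#\left(\mathcal S_F(K,T,\alpha,\xi)\cap\Z^n\right).
\end{align*}
The region has thickness about $T^{1-\alpha}$. The value $\alpha=d$ corresponds to Diophantine equations and to the Oppenheim problem.

The hypotheses of all the theorems involve the quantity
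\begin{equation}\label{sigma}
\sigma_L(\alpha)=\sum_{\bm\mu\in\N_0^L}(\alpha-|\bm\mu|)_+\qquad(L\ge1).
\end{equation}
It is continuous and increasing in $\alpha$, and equals $\binom{\alpha+L}{L+1}$ when $\alpha$ is an integer. In particular $\sigma_1(\alpha)=\alpha(\alpha+1)/2$ for integral $\alpha$, and $\sigma_1(\alpha)\le(\alpha+\frac12)^2/2$ always.

\section{The Number of Solutions at Almost Every Level}

Sarnak~\cite{Sa} asked how $\mathcal N_F$ compares with the volume of $\mathcal S_F$ at the level $\xi=0$. Adiceam and Marmon~\cite{AM} obtained an asymptotic formula for $\alpha<1$, and upper bounds with a secondary term for $\alpha>1$ under a flatness condition. Under a curvature hypothesis, Huang's theorem~\cite{Hu} gives the asymptotic formula for $\alpha<2$.

For larger $\alpha$ and a general form, the standard tools are Weyl and van der Corput differencing. About $\alpha$ differences are needed, and each halves the saving, so that the number of variables is exponential in $\alpha$. For equations this led to Birch's condition $\mathfrak B(F)>(d-1)2^d$ in~\cite{Bi}. It was refined in~\cite{BP}, and recently lowered to $\mathfrak B(F)\ge2^{d+1}-3$ by Diao and Wurzinger~\cite{DW}. See~\cite{RM} for an approach that allows real coefficients. Averaging over $\xi$ by Parseval's identity only halves such bounds.

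Quadratic bounds are known in two special settings. One is that of diagonal forms, through the main conjecture in Vinogradov's mean value theorem~\cite{BDG,Wo}. The other is that of function fields with a large constant field, where Hase--Liu~\cite{HL} uses the Riemann Hypothesis for varieties. The first theorem gives such a bound for general real forms.

\begin{thm}[Counting solutions at almost every level]\label{levels}
Let $K$ satisfy $(\mathcal H)$. Assume that, for some $L\ge1$,
\begin{equation}\label{cond}
\sigma_L(\alpha)<\min\left\{\mathfrak B(F),\ \binom{d+L-1}{L}\right\}.
\end{equation}
Then there is $\delta>0$ such that
$$\int_\R\big|\mathcal N_F(K,T,\alpha,\xi)-\V_n\left(\mathcal S_F(K,T,\alpha,\xi)\right)\big|\dd\xi\ \ll\ T^{n+d-\alpha-\delta}.$$
Condition \eqref{cond} holds in each of the following cases:
\begin{itemize}
\item[(1)] $\alpha$ is an integer, and both $\mathfrak B(F)$ and $d$ exceed $\alpha(\alpha+1)/2$;
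\item[(2)] $d$ is large in terms of $L$, $\alpha\le d^{1-1/(L+1)}$ and $\mathfrak B(F)>\lceil\alpha\rceil^{L+1}$.
\end{itemize}
\end{thm}

The integral of the volume alone is $2\V_n(K)T^{n+d-\alpha}$, and the levels that occur lie in an interval of length $O(T^d)$. Outside a set of levels of measure $O(T^{d-\delta/2})$, one has $\mathcal N_F=\V_n(\mathcal S_F)+O(T^{n-\alpha-\delta/2})$. No Diophantine condition on the coefficients is needed.

To illustrate the gain, take $\alpha=30$, so that $2^\alpha>10^9$. For a nonsingular form, $466$ variables suffice if $d\ge466$, and $4961$ suffice if $d\ge100$.

If the form splits into two blocks, the lower bound holds without exception, and in particular at $\xi=0$.

\begin{coro}[Sums of two forms at every level]\label{split}
For $i=1,2$, let $F_i$ be a real form of degree $d$ in $n_i$ variables satisfying \eqref{cond}, and let $K_i$ be a closed ball on which $\nabla F_i$ does not vanish. Put $F(\bm x_1,\bm x_2)=F_1(\bm x_1)+F_2(\bm x_2)$, $K=K_1\times K_2$ and $n=n_1+n_2$. Then, for some $\delta>0$ and uniformly in $\xi\in\R$,
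$$\mathcal N_F(K,T,\alpha,\xi)\ \ge\ \V_n\left(\mathcal S_F(K,T,\alpha,\xi)\right)-O\left(T^{n-\alpha-\delta}\right).$$
\end{coro}

\section{Unimodular Distortions of a Form along a Curve}

Athreya and Margulis~\cite{AtM} proved a quantitative Oppenheim theorem for $Q\circ\g$, where $Q$ is a quadratic form and $\g$ is Haar--generic in $SL_n(\R)$. They asked for the analogue in higher degree. Answers were given by Kelmer and Yu~\cite{KY}, by Kleinbock and Skenderi~\cite{KS}, and for all forms by Adiceam and Marmon~\cite{AM}.

These results rest on second moment formulae on the space of lattices, and thus use all $n^2-1$ parameters of the group. They say nothing about a curve in $SL_n(\R)$. One--parameter families were treated by Bourgain~\cite{Bo} and by Schindler~\cite{Sc} for diagonal ternary forms, by means of Dirichlet polynomials. The next theorem treats general forms.

\begin{thm}[The Oppenheim problem along a curve]\label{curves}
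Let $\theta\mapsto\g_\theta\in SL_n(\R)$ be a real analytic map on an open interval $I$. Assume one of the following.
\begin{itemize}
\item[(A)] The form $F$ has a nonsingular real zero, the curve is Zariski dense in $SL_n(\R)$, and $\sigma_1(\alpha)<n$.
\item[(B)] The form $F$ is nonsingular and indefinite, $n>d(d+1)/2$ and $\alpha<d+1/(d+1)$. The curve is the group of transvections
$$\g_\theta\bm x=\bm x+\theta\,\ell(\bm x)\,\bm v,$$
where the real vector $\bm v$ and the real linear form $\ell$ lie in a certain dense Zariski open subset, depending on $F$, of the variety $\{\ell(\bm v)=0\}$.
\end{itemize}
Let $\xi\in\R$. Then, for almost every $\theta\in I$, there is $c>0$ such that
\begin{equation}\label{lower}
\#\left\{\bm x\in\Z^n\cap B_n(T):\ |F(\g_\theta\bm x)-\xi|\le T^{d-\alpha}\right\}\ \ge\ c\,T^{n-\alpha}
\end{equation}
for all large $T$. In particular, in both cases, if $n>d(d+1)/2$ then $F(\g_\theta\Z^n)$ is dense in $\R$ for almost every $\theta$.
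\end{thm}

Case (A) makes no assumption on the singular locus, and allows every $\alpha<\sqrt{2n}-\frac12$. When $\alpha>d$, the bound \eqref{lower} yields uniform approximation: for every small $\eta>0$, there is a nonzero $\bm x\in\Z^n$ with
$$|F(\g_\theta\bm x)-\xi|\le\eta\qquad\text{and}\qquad\|\bm x\|\le\eta^{-1/(\alpha-d)}.$$

\section{Values of an Analytic Function at Rational Points}

Let $f$ be real analytic on a connected open set $\mathcal U\subset\R^n$. Define its \emph{$L$-th gradient rank} by
$$\rho_L(f)=\max_{\bm z\in\mathcal U,\ Y\in\R^{n\times L}}\ \dim\operatorname{span}\left\{\nabla\partial_Y^{\bm\mu}f(\bm z):\ \bm\mu\in\N_0^L\right\}.$$
This is the dimension of the space spanned by $\nabla f$ along a general $L$-dimensional affine subspace. For instance, $\rho_1(f)=n$ for $f(\bm z)=\sum z_i^c$ with $c\notin\Z$ on the positive orthant.

\begin{thm}[Equidistribution at the scale $T^{-\alpha}$]\label{main}
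Let $K\subset\mathcal U$ satisfy $(\mathcal H)$, and assume that $\sigma_L(\alpha)<\rho_L(f)$ for some $L\ge1$. Then there is $\delta>0$ such that, uniformly in $\eta\ge T^{-\alpha}$,
\begin{multline}\label{mainest}
\int_\R\Big|\#\left\{\bm x\in\Z^n\cap T\cdot K:\ |f(\bm x/T)-\xi|\le\eta\right\}\\
-T^n\,\V_n\left(\{\bm z\in K:\ |f(\bm z)-\xi|\le\eta\}\right)\Big|\dd\xi\ \ll\ \eta\,T^{n-\delta}.
\end{multline}
\end{thm}

When $\rho_1(f)=n$ and $\alpha$ is an integer, the condition reads $n>\alpha(\alpha+1)/2$. This is the critical number of variables in Vinogradov's mean value theorem of degree $\alpha$. Here, however, $f$ need not be a sum of functions of one variable.

The proof follows the plan of Vinogradov's method, in the form given by Heath--Brown~\cite{HB}. The variable is shifted along a progression and $f$ is replaced by its Taylor polynomial. A mean value estimate is then combined with a spacing estimate for the Taylor coefficients. For one exponential sum this saves only a small power of $T$, whereas the circle method would need a saving of about $T^{-\alpha/2}$ even on average over the level.

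The point is to apply the method to an \emph{arbitrary} bounded function with spectrum in a dyadic band, in place of $\e(\cdot)$. By duality, any power saving is then enough. Such a function has a large average along at most about $T^{\sigma_L(\alpha)}$ essentially different Taylor polynomials, however large their degree. On the other hand, each of these arises from a proportion at most about $T^{-\rho_L(f)}$ of the lattice points.

The first of these two counts comes from the decoupling theorems of Bourgain, Demeter and Guth~\cite{BDG} and of Guo and Zhang~\cite{GZ}. They are transferred to a cone by the iteration of Pramanik and Seeger~\cite{PS}, as in~\cite{BD}. For $L=1$, the resulting inequality is a discrete relative of estimates for averages over curves~\cite{BGHS}, for restricted projections~\cite{GGW} and for small caps~\cite{DGW}. What is new is its use in Diophantine counting.

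\paragraph{Limitations.} Theorem~\ref{levels} says nothing about an individual level, so that Sarnak's level $\xi=0$ is reached only in Corollary~\ref{split} and Theorem~\ref{curves}. A form of degree $d$ has $\rho_1(F)\le d$. For this reason a polynomial bound for a fixed form is obtained only for $\alpha\le d^{1-\eps}$, and not for equations. Finally, the expected range in Case (A) of Theorem~\ref{curves} is $\alpha<n$, which is not attained.

\section{Structure of the Memoir}

The table indicates where each statement is proved and what the proof depends on.

\begin{center}
\begin{tabular}{||c||c||c||}
\hline\hline
Statement & Proof & Main ingredients\\
\hline\hline
Theorem~\ref{main} & Chapter~\ref{chequi} & Theorem~\ref{mvt}, Lemma~\ref{spacing}\\
\hline
Theorem~\ref{levels}, Corollary~\ref{split} & Chapter~\ref{chforms} & Theorem~\ref{main}, Lemma~\ref{rank}\\
\hline
Theorem~\ref{curves} & Chapter~\ref{chcurves} & Propositions~\ref{lip} and~\ref{reduction}\\
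\hline\hline
\end{tabular}
\end{center}

\chapter{A Mean Value Theorem for Band--Limited Functions}

Fix integers $L,D\ge1$. Let $\mathcal D=\binom{D+L}{L}$ and $\Gamma(\bm s)=(\bm s^{\bm\mu})_{|\bm\mu|\le D}\in\R^{\mathcal D}$. Call $G:\R\to\C$ \emph{admissible} if it is continuous, $|G|\le1$, and its spectrum lies in $\{1/2\le|\zeta|\le2\}$. By Bernstein's inequality, such a function is smooth and $|G'|\ll1$. For an integer $M\ge1$ and $\bm c\in\R^{\mathcal D}$, set
$$\mathcal A_MG(\bm c)=\frac1{M^L}\sum_{\bm t\in\{0,\dots,M-1\}^L}G\big(\bm c\cdot\Gamma(\bm t/M)\big).$$
This chapter proves the following estimate.

\begin{thm}[Mean value theorem]\label{mvt}
There is $p=p(L,D)\ge2$ such that, for all $A\ge1$ and $\eps>0$, all $\lambda\ge M$ and all admissible $G$,
$$\int_{\|\bm c\|\le A\lambda}|\mathcal A_MG(\bm c)|^p\dd\bm c\ \ll\ \lambda^\eps\prod_{|\bm\mu|\le D}\max\left\{1,\frac{\lambda}{M^{|\bm\mu|}}\right\}.$$
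The implied constant depends only on $L$, $D$, $A$ and $\eps$.
\end{thm}

The bound is sharp up to $\lambda^\eps$. Indeed, for $G=\e(\cdot)$ the integrand is $\gg1$ near every point with $c_{\bm\mu}\in M^{|\bm\mu|}\Z$ for all $\bm\mu$.

\section{Decoupling at Large Exponents}

For $j\ge1$, put $\Phi_j(\bm s)=(\bm s^{\bm\mu})_{1\le|\bm\mu|\le j}$ and $\mathcal K_j=\sum_{1\le|\bm\mu|\le j}|\bm\mu|$.

\begin{thm}[Bourgain, Demeter \& Guth; Guo \& Zhang]\label{dec}
Let $p$ be large enough in terms of $j$ and $L$, and let $\eps>0$. Partition $[0,1)^L$ into $N^L$ cubes $Q$ of side $1/N$. For each $Q$, let $u_Q$ be a Schwartz function with spectrum in the $N^{-j}$-neighbourhood of $\Phi_j(Q)$. Then
\begin{equation}\label{decineq}
\Big\|\frac1{N^L}\sum_Qu_Q\Big\|_p^p\ \ll\ N^{-\mathcal K_j+\eps}\cdot\frac1{N^L}\sum_Q\|u_Q\|_p^p.
\end{equation}
\end{thm}

This is the $\ell^pL^p$ decoupling theorem~\cite[Theorem~1.2]{GZ}, whose exponent equals $L(1-1/p)-\mathcal K_j/p$ for large $p$. See~\cite{GZK} for the formulation in terms of Fourier supports. The case $j=1$ is the interpolation between Plancherel's theorem and the trivial $L^\infty$ bound. The case $L=1$ follows from~\cite{BDG}, and it is the only one needed for Theorem~\ref{curves} and for Case (1) of Theorem~\ref{levels}.

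Inequality \eqref{decineq} is invariant under invertible linear changes of variables. It also holds for functions of additional variables, provided that the projections of their spectra lie in the stated sets. To see this, apply it on each slice and integrate.

\section{Proof of the Mean Value Theorem}

Choose $p$ so that Theorem~\ref{dec} holds for $1\le j\le D$. Put $N=\lceil\lambda^\eps\rceil$, with $\eps<1$. It suffices to prove the bound with $\lambda^{O(\eps)}$ in place of $\lambda^\eps$. One may assume that $\lambda$, and hence $N$, is large.

A smooth partition of unity in frequency writes $G$ as a sum of $O(N^{D+1})$ functions. Each is $O(1)$ and has its spectrum within $N^{-D-1}$ of a point $\zeta_0$ with $1/4\le|\zeta_0|\le4$. At the cost of a factor $O(N^{(D+1)p})$, assume that $G$ is one of these pieces.

Fix a Schwartz function $\psi$ on $\R^{\mathcal D}$ with $|\psi|\ge1$ on the ball of radius $A$ and with spectrum in the unit ball. For $\bm s$ in the set of nodes $S=M^{-1}\{0,\dots,M-1\}^L$, let
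$$v_{\bm s}(\bm c)=\psi(\bm c/\lambda)\,G\big(\bm c\cdot\Gamma(\bm s)\big).$$
Then $\|v_{\bm s}\|_p^p\ll\lambda^{\mathcal D}$, and the spectrum of $v_{\bm s}$ consists of points
\begin{equation}\label{spec}
\zeta\,\Gamma(\bm s)+\bm r\qquad\text{with}\qquad|\zeta-\zeta_0|\le N^{-D-1},\quad\|\bm r\|\le1/\lambda.
\end{equation}

For $m\ge0$, let $\mathcal Q_m$ be the partition of $[0,1)^L$ into half--open cubes of side $N^{-m}$. Define
$$U_Q=\frac{N^{mL}}{M^L}\sum_{\bm s\in S\cap Q}v_{\bm s}\quad(Q\in\mathcal Q_m),\qquad E_m=\frac1{N^{mL}}\sum_{Q\in\mathcal Q_m}\|U_Q\|_p^p.$$
Each $U_Q$ is the average of the $U_{Q'}$ over the $N^L$ cubes $Q'\in\mathcal Q_{m+1}$ contained in $Q$. The integral to be estimated is at most $E_0$.

Let $m_0$ be the least integer with $N^{m_0}\ge M$. Then $m_0\le1+1/\eps$, and a cube of $\mathcal Q_{m_0}$ contains at most one node. Hence
\begin{equation}\label{last}
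E_{m_0}\ll N^{Lp}\lambda^{\mathcal D}.
\end{equation}

For $0\le m<m_0$, let $j_m$ be the largest $j\in\{1,\dots,D\}$ such that $N^{mj+D+1}\le\lambda$. If there is none, put $j_m=0$ and $\mathcal K_0=0$. The claim is that
\begin{equation}\label{step}
E_m\ll N^{-\mathcal K_{j_m}+\eps}E_{m+1}.
\end{equation}
For $j_m=0$ this follows from convexity. Otherwise, fix $Q=\bm a+N^{-m}[0,1)^L$. By the binomial theorem there is an invertible linear map $\Lambda$ of $\R^{\mathcal D}$ such that
$$\Lambda\,\Gamma(\bm s)=\Gamma(\bm s'),\qquad\bm s'=N^m(\bm s-\bm a),$$
and its $\bm\mu$-th coordinate has norm $O(N^{m|\bm\mu|})$. Apply $\zeta_0^{-1}\Lambda$ to a point \eqref{spec} with $\bm s\in Q$. For $1\le|\bm\mu|\le j_m$, the $\bm\mu$-th coordinate of the image is
$$(\bm s')^{\bm\mu}+O\left(N^{-D-1}+N^{m|\bm\mu|}/\lambda\right)=(\bm s')^{\bm\mu}+O\left(N^{-D-1}\right).$$
After projection onto these coordinates, the spectrum of $U_{Q'}$ therefore lies in the $N^{-j_m}$-neighbourhood of $\Phi_{j_m}\big(N^m(Q'-\bm a)\big)$. Theorem~\ref{dec} applies to $U_Q$, and averaging over $Q$ gives \eqref{step}.

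For $1\le|\bm\mu|\le D$, let $m_{\bm\mu}$ be the number of $m\in\{0,\dots,m_0-1\}$ with $j_m\ge|\bm\mu|$. Then
$$\sum_{m<m_0}\mathcal K_{j_m}=\sum_{1\le|\bm\mu|\le D}|\bm\mu|\,m_{\bm\mu}.$$
Either $m_{\bm\mu}=m_0$, or $N^{m_{\bm\mu}|\bm\mu|+D+1}>\lambda$. In both cases,
$$N^{-|\bm\mu|m_{\bm\mu}}\le N^{D+1}\max\left\{M^{-|\bm\mu|},\lambda^{-1}\right\}.$$
Iterate \eqref{step} and use \eqref{last}, noting that $N^{m_0}\le N\lambda$. This yields
$$E_0\ll\lambda^{O(\eps)}\lambda^{\mathcal D}\prod_{1\le|\bm\mu|\le D}\max\left\{M^{-|\bm\mu|},\lambda^{-1}\right\}=\lambda^{O(\eps)}\prod_{|\bm\mu|\le D}\max\left\{1,\lambda M^{-|\bm\mu|}\right\},$$
which proves Theorem~\ref{mvt}.\qed

\chapter{Equidistribution of the Values of an Analytic Function}\label{chequi}

Theorem~\ref{main} is proved in a dual form, with some uniformity that Chapter~\ref{chcurves} will need. Let $f_\omega(\bm z)$ be real analytic in $(\bm z,\omega)\in\mathcal U\times(-\omega_0,\omega_0)$, and let $K\subset\mathcal U$ satisfy $(\mathcal H)$. Throughout the chapter, $T$ is large and $|\omega|\le1/T$. All estimates are uniform in $\omega$.

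\begin{prop}\label{lip}
Assume that $\sigma_L(\alpha)<\rho_L(f_0)$. There is $\delta>0$ such that, for every $g:\R\to[-1,1]$ with Lipschitz constant at most $T^\alpha$,
$$\sum_{\bm x\in\Z^n\cap T\cdot K}g\big(f_\omega(\bm x/T)\big)=T^n\int_Kg\big(f_\omega(\bm z)\big)\dd\bm z+O\left(T^{n-\delta}\right).$$
Consequently, \eqref{mainest} holds for $f_\omega$.
\end{prop}

\begin{proof}[Deduction of \eqref{mainest}]
Let $\chi(\xi)$ be the sign of the difference inside the absolute value in \eqref{mainest}, and put
$$g(u)=\frac1{2\eta}\int_{u-\eta}^{u+\eta}\chi(\xi)\dd\xi.$$
Then $|g|\le1$, and $g$ has Lipschitz constant at most $1/\eta\le T^\alpha$. By Fubini's theorem, the left--hand side of \eqref{mainest} is $2\eta$ times the difference between the sum and the integral term in the proposition.
\end{proof}

\section{Spacing of the Taylor Coefficients}

Put $k=\rho_L(f_0)$. There are a point of $\mathcal U$, a matrix $Y$ and multi--indices $\bm\mu_1,\dots,\bm\mu_k$ such that the gradients of the functions $\partial_Y^{\bm\mu_i}f_0$ are independent at that point. This says that a certain polynomial in the entries of $Y$ is nonzero. So $Y$ may be taken \emph{integral}. Fix these data, and let $D_0=\max_i|\bm\mu_i|$.

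For $\bm u\in[0,1)^n$, put $\mathcal X=(\bm u+\Z^n)\cap T\cdot K$. The estimates below are also uniform in $\bm u$.

\begin{lem}\label{spacing}
There are $c,C>0$ with the following property for every $\eps\in(0,1/2)$. After $O(T^{n-c\eps})$ points are removed from $\mathcal X$, any subset on which each of the $k$ functions $\partial_Y^{\bm\mu_i}f_\omega(\bm x/T)$ varies by $O(T^{-1+(D_0+1)\eps})$ has $O(T^{n-k+C\eps})$ elements.
\end{lem}

\begin{proof}
Complete the $k$ functions $\partial_Y^{\bm\mu_i}f_\omega$ by $n-k$ coordinate functions to a map $\Psi_\omega:\mathcal U\to\R^n$. Choose the coordinates so that the Jacobian $J_\omega$ is not identically zero for $\omega=0$. Fix a compact neighbourhood $K'\subset\mathcal U$ of $K$. Near each point of $K'$, some directional derivative of $J_0$, of some order, is bounded away from zero. The one--dimensional sublevel set lemma thus gives
$$\V_n\left(\{\bm z\in K':|J_0(\bm z)|\le\tau\}\right)\ll\tau^c$$
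for some $c>0$.

Take $\tau=T^{-\eps}$ and remove the points with $|J_\omega(\bm x/T)|\le\tau$. On the unit cube around such a point $\bm x$, one has $|J_0(\cdot/T)|\le\tau+O(1/T)\le2\tau$. Hence $O(T^{n-c\eps})$ points are removed.

At a remaining point $\bm z=\bm x/T$, the differential of $\Psi_\omega$ has an inverse of norm $O(1/\tau)$. By Taylor's formula there is $c_1>0$ such that
$$\|\Psi_\omega(\bm z')-\Psi_\omega(\bm z)\|\gg\tau\|\bm z'-\bm z\|\qquad\text{whenever }\|\bm z'-\bm z\|\le c_1\tau.$$
Cover $K$ by $O(\tau^{-n})$ cubes of diameter $c_1\tau$. Fix one of them, and fix the $n-k$ chosen coordinates of $\bm x$, which can be done in $O(T^{n-k})$ ways. The points of the subset meeting these conditions are at mutual distance $O(T^{(D_0+2)\eps})$, so there are $O(T^{k(D_0+2)\eps})$ of them. The lemma follows with $C=n+k(D_0+2)$.
\end{proof}

\section{A Single Band of Frequencies}

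Since $\sigma_L(\alpha)<k$, one can fix $\eps\in(0,1/2)$ such that
\begin{equation}\label{choice}
\sigma'+(C+3)\eps<k,\qquad\text{where}\qquad\sigma'=\sum_{\bm\mu\in\N_0^L}\big(\alpha+\eps-(1-\eps)|\bm\mu|\big)_+.
\end{equation}

\begin{lem}\label{band}
There is $\delta>0$ such that, for $T^{1-\eps}\le\lambda\le2T^{\alpha+\eps}$ and every admissible $G$,
$$\sum_{\bm x\in\mathcal X}G\big(\lambda f_\omega(\bm x/T)\big)\ll T^{n-\delta}.$$
\end{lem}

\begin{proof}
Put $M=\lfloor T^{1-\eps}\rfloor$ and $h=M/T$. Fix an integer $D\ge\max\{D_0,(\alpha+1)/\eps\}$, so that $\lambda h^{D+1}\ll1/T$.

For $\bm t\in\{0,\dots,M-1\}^L$, the vector $Y\bm t$ is integral and has length $O(M)$. By $(\mathcal H)$, replacing $\bm x$ with $\bm x+Y\bm t$ in the summand changes the sum by $O(T^{n-\eps})$. Moreover, Taylor's formula gives
$$\lambda f_\omega\left(\frac{\bm x+Y\bm t}T\right)=\bm c(\bm x)\cdot\Gamma(\bm t/M)+O(1/T),\qquad c_{\bm\mu}(\bm x)=\frac{\lambda h^{|\bm\mu|}}{\bm\mu!}\,\partial_Y^{\bm\mu}f_\omega(\bm x/T).$$
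Averaging over $\bm t$ shows that the sum to be estimated equals
\begin{equation}\label{avg}
\sum_{\bm x\in\mathcal X}\mathcal A_MG\big(\bm c(\bm x)\big)+O\left(T^{n-\eps}\right).
\end{equation}
Note that $\|\bm c(\bm x)\|\ll\lambda$.

Let $p$ be as in Theorem~\ref{mvt}, and put $\delta=\eps\min\{c,\,1/(p+\mathcal D)\}$. Partition $\R^{\mathcal D}$ into unit cubes. Call a cube \emph{bad} if it contains a point $\bm c(\bm x)$ at which $|\mathcal A_MG|\ge T^{-\delta}$. The function $\mathcal A_MG$ has a bounded gradient, so the integral of $|\mathcal A_MG|^p$ over a bad cube is $\gg T^{-\delta(p+\mathcal D)}\ge T^{-\eps}$. Also,
$$\prod_{|\bm\mu|\le D}\max\{1,\lambda M^{-|\bm\mu|}\}\ll T^{\sigma'}.$$
Theorem~\ref{mvt}, applied with $\eps/(\alpha+1)$, shows that there are $O(T^{\sigma'+2\eps})$ bad cubes.

When $\bm c(\bm x)$ stays in one unit cube, each function $\partial_Y^{\bm\mu_i}f_\omega(\bm x/T)$ varies by
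$$O\left(\lambda^{-1}h^{-D_0}\right)=O\left(T^{-1+(D_0+1)\eps}\right).$$
By Lemma~\ref{spacing} and \eqref{choice}, the number of $\bm x\in\mathcal X$ for which $\bm c(\bm x)$ lies in a bad cube is
$$\ll T^{n-c\eps}+T^{\sigma'+2\eps}\cdot T^{n-k+C\eps}\ll T^{n-\delta}.$$
Every other $\bm x$ contributes at most $T^{-\delta}$ to \eqref{avg}. The lemma follows.
\end{proof}

\section{Completion of the Proof}

\begin{proof}[Proof of Proposition~\ref{lip}]
If $g$ is bounded and has Lipschitz constant $O(T^\beta)$ with $0\le\beta<1$, then comparison on unit cubes, together with $(\mathcal H)$, gives the asserted formula with error $O(T^{n-1+\beta})$. This settles the case $\alpha<1$. Assume therefore that $\alpha\ge1$.

Let $\phi$ be an even Schwartz function whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Write $\phi_\lambda(u)=\lambda\phi(\lambda u)$ and $\lambda_i=2^iT^{1-\eps}$. Let $i_0$ be the least index with $\lambda_{i_0}\ge T^{\alpha+\eps}$. The Lipschitz bound on $g$ gives
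$$g=g*\phi_{\lambda_0}+\sum_{i=1}^{i_0}g_i+O(T^{-\eps}),\qquad g_i=g*(\phi_{\lambda_i}-\phi_{\lambda_{i-1}}).$$
The first term has Lipschitz constant $O(T^{1-\eps})$, and is covered by the opening remark.

Each $g_i(u)$ is a bounded multiple of $G(\lambda_iu)$ for an admissible $G$. Lemma~\ref{band} with $\bm u=\bm 0$ bounds its contribution to the sum by $O(T^{n-\delta})$. Integrating the same lemma over $\bm u\in[0,1)^n$ bounds its contribution to the integral term by the same amount. As $i_0\ll\log T$, the proposition holds with a smaller $\delta$. This also completes the proof of Theorem~\ref{main}.
\end{proof}

\chapter{Counting Solutions for a Fixed Form}\label{chforms}

This chapter derives Theorem~\ref{levels} and Corollary~\ref{split} from Theorem~\ref{main}.

\section{The Gradient Rank of a Form}

The proof of the next lemma uses Birch's device~\cite{Bi} of intersecting with a diagonal.

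\begin{lem}\label{rank}
For every $L\ge1$, one has $\rho_L(F)\ge\min\left\{\mathfrak B(F),\binom{d+L-1}L\right\}$.
\end{lem}

\begin{proof}
Let $\mathcal P$ be the space of complex forms of degree $d-1$ in $\bm t=(t_0,\dots,t_L)$. It has dimension $\binom{d+L-1}L$. Put $k=\rho_L(F)$ and assume that $k<\dim\mathcal P$. It must be shown that $\mathfrak B(F)\le k$.

For an $n\times(L+1)$ matrix $W$, consider the linear map
$$\mathcal P^*\to\C^n,\qquad\varphi\mapsto\varphi\big(\nabla F(W\bm t)\big),$$
where $\varphi$ acts on each coordinate. Its image is spanned by the coefficients of $\nabla F(W\bm t)$. So its rank is at most $k$ for every real $W$, and hence for every complex $W$.

Fix a subspace $E\subset\mathcal P^*$ of dimension $k+1$. Every such map has a nontrivial kernel in $E$. Thus the variety of pairs $([\varphi],W)\in\mathbb P(E)\times\C^{n(L+1)}$ with $\varphi(\nabla F(W\bm t))=\bm 0$ has dimension at least $n(L+1)$. Its fibre $Z$ above some $[\varphi]$ then has codimension at most $k$ in $\C^{n(L+1)}$. This fibre is a cone.

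Powers of linear forms span $\mathcal P$, so there is $\bm b\in\C^{L+1}$ with $\varphi((\bm b\cdot\bm t)^{d-1})\neq0$. The matrices $W=\bm z\bm b^{T}$, with $\bm z\in\C^n$, form a linear space of dimension $n$. It meets $Z$ in dimension at least $n-k$. For these matrices, $\nabla F(W\bm t)=(\bm b\cdot\bm t)^{d-1}\nabla F(\bm z)$. The intersection is therefore $\{\nabla F(\bm z)=\bm 0\}$, whence $\mathfrak B(F)\le k$.
\end{proof}

\section{Proofs of the Counting Estimates}

\begin{proof}[Proof of Theorem~\ref{levels}]
By Lemma~\ref{rank} and \eqref{cond}, Theorem~\ref{main} applies to $f=F$ with $\eta=T^{-\alpha}$. Rescaling the level by $T^d$ gives the estimate.

Case (1) is \eqref{cond} with $L=1$. In Case (2), put $a=\lceil\alpha\rceil$. Then $\sigma_L(\alpha)\le\binom{a+L}{L+1}\le a^{L+1}<\mathfrak B(F)$. Moreover, as $d\to\infty$,
$$\binom{a+L}{L+1}\le\frac{(a+L)^{L+1}}{(L+1)!}\le(1+o(1))\frac{d^L}{(L+1)!}<\frac{d^L}{L!}\le\binom{d+L-1}{L}.\qedhere$$
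\end{proof}

\begin{proof}[Proof of Corollary~\ref{split}]
Let $\nu_i$ be the image under $F_i$ of Lebesgue measure on $K_i$. It has a bounded density, because $\nabla F_i\ne\bm 0$ on $K_i$. Let $\nu_i^T$ be the image under $F_i$ of the measure giving mass $T^{-n_i}$ to each point of $T^{-1}\Z^{n_i}\cap K_i$.

Choose $\eps>0$ such that \eqref{cond} still holds with $\alpha+\eps$. Put $b=T^{-\alpha}$ and $\eta=bT^{-\eps}$. Let $u_i$ and $u_i^T$ be the convolutions of $\nu_i$ and $\nu_i^T$ with the uniform density on $[-\eta,\eta]$. Theorem~\ref{main} says that $\|u_i^T-u_i\|_1\ll T^{-\delta}$.

Set $m_i=\min\{u_i,u_i^T\}$. Since $u_i$ and $m_i$ are bounded, one has everywhere on $\R$
$$u_1^T*u_2^T\ \ge\ m_1*m_2\ =\ u_1*u_2-(u_1-m_1)*u_2-m_1*(u_2-m_2)\ \ge\ u_1*u_2-O(T^{-\delta}).$$
Let $I(r)$ be the closed interval with centre $\xi/T^d$ and radius $r$. Integrating over $I(b-2\eta)$ gives
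$$(\nu_1^T*\nu_2^T)\big(I(b)\big)\ \ge\ (\nu_1*\nu_2)\big(I(b-4\eta)\big)-O(bT^{-\delta})\ \ge\ (\nu_1*\nu_2)\big(I(b)\big)-O(\eta+bT^{-\delta}).$$
Multiplication by $T^n$ proves the corollary.
\end{proof}

\chapter{Counting Solutions along a Curve of Distortions}\label{chcurves}

This chapter proves Theorem~\ref{curves}. The idea is to apply Theorem~\ref{main} to the function giving the value of $\theta$ at which a point lies on the distorted hypersurface. This function is not a polynomial, and its gradient rank is much larger than that of $F$.

\section{Reduction to a Gradient Rank}

Put $\Phi(\theta,\bm z)=F(\g_\theta\bm z)$. Call $(\theta_0,\bm z_0)$ \emph{regular} if $\|\bm z_0\|<1$ and if, at this point,
$$\Phi=0,\qquad\partial_\theta\Phi\neq0,\qquad\nabla_{\bm z}\Phi\ne\bm 0.$$
The equation $\Phi(\theta,\bm z)=\omega$ then defines an analytic function $\theta=f_\omega(\bm z)$. Here $\omega$ is small and $\bm z$ lies in an open ball $\mathcal U\subset B_n(1)$ centred at $\bm z_0$. One has
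\begin{equation}\label{grad}
\nabla f_0(\bm z)=-\frac{\nabla_{\bm z}\Phi}{\partial_\theta\Phi}\big(f_0(\bm z),\bm z\big).
\end{equation}

\begin{prop}\label{reduction}
Let $(\theta_0,\bm z_0)$ be regular, let $\sigma_1(\alpha)<\rho_1(f_0)$ and let $\xi\in\R$. Then the conclusion \eqref{lower} holds for almost every $\theta$ in a neighbourhood of $\theta_0$.
\end{prop}

\begin{proof}
Let $K\subset\mathcal U$ be a closed ball centred at $\bm z_0$. Since $\nabla f_0(\bm z_0)\neq\bm 0$, there is a neighbourhood $I_0$ of $\theta_0$ such that
$$\V_n\left(\{\bm z\in K:|f_\omega(\bm z)-\theta|\le\eta\}\right)\gg\eta$$
for $\theta\in I_0$ and all small $\omega$ and $\eta$.

Let $T_j=2^j$. Take $\omega=\xi/T_j^d$ and $\eta=\kappa T_j^{-\alpha}$, where $\kappa>0$ is a small constant. For large $j$, one has $|\omega|\le1/T_j$. Proposition~\ref{lip} then applies, with an exponent slightly larger than $\alpha$. It shows that
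\begin{equation}\label{many}
\#\left\{\bm x\in\Z^n\cap T_j\cdot K:\ |f_\omega(\bm x/T_j)-\theta|\le\eta\right\}\gg\eta\,T_j^n
\end{equation}
for all $\theta\in I_0$ outside a set of measure $O(T_j^{-\delta})$. By the Borel--Cantelli lemma, for almost every $\theta\in I_0$ the bound \eqref{many} holds for all large $j$.

Let $T_j\le T<T_{j+1}$. A point counted in \eqref{many} lies in $B_n(T)$ and satisfies
$$|F(\g_\theta\bm x)-\xi|=T_j^d\,|\Phi(\theta,\bm x/T_j)-\omega|\ll\kappa\,T^{d-\alpha}.$$
For $\kappa$ small enough this is at most $T^{d-\alpha}$, and \eqref{lower} follows.
\end{proof}

Now $\sigma_1(d+\frac1{d+1})=\frac{d(d+1)}2+1$. So it is enough to find, for all but countably many $\theta_0$, a regular point at which
$$\rho_1(f_0)=n\ \text{ in Case (A)},\qquad\rho_1(f_0)\ge\frac{d(d+1)}2+1\ \text{ in Case (B)}.$$
The density statement then follows. Indeed, if $n>d(d+1)/2$ one can take $\alpha>d$, and let $\xi$ range over the rationals.

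\section{Zariski Dense Curves}

Assume (A). Let $\mathcal Z$ be the manifold of nonsingular real zeros of $F$. Consider the function
$$(\theta,\bm u)\in I\times\mathcal Z\ \longmapsto\ \nabla F(\bm u)\cdot\g_\theta'\g_\theta^{-1}\bm u.$$
Suppose that it vanishes identically. The vector fields $\g_\theta'\g_\theta^{-1}\bm u$ are then tangent to $\mathcal Z$. So some $\bm z\ne\bm 0$ satisfies $F(\g_\theta\bm z)=0$ on an interval of values of $\theta$. By analyticity and Zariski density, $F$ vanishes on $SL_n(\R)\cdot\bm z$, which is absurd.

Hence there is $\bm u\in\mathcal Z$ for which this function of $\theta$ has only isolated zeros. For every other $\theta_0$, a small multiple $\bm z_0$ of $\g_{\theta_0}^{-1}\bm u$ gives a regular point.

\begin{lem}
At such a regular point, $\rho_1(f_0)=n$.
\end{lem}

\begin{proof}
Exactly one real irreducible factor $F_0$ of $F$ vanishes at $\bm u$, and it is a simple factor. Near $\g_{\theta_0}\bm z_0$, the forms $F$ and $F_0$ have the same zeros, and their gradients are proportional at those zeros.

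Choose $\bm y$ with $\bm y\cdot\nabla f_0(\bm z_0)\ne0$. It is independent of $\bm z_0$, because $f_0$ is homogeneous of degree $0$. Suppose that $\rho_1(f_0)<n$. Then there is $\bm w\neq\bm 0$ with $\bm w\cdot\nabla f_0(\bm z_0+t\bm y)=0$ for all small $t$.

For an $n\times n$ matrix $\g$, let $\mathcal R(\g)$ be the resultant of the two binary forms
$$F_0\big(\g(s\bm z_0+t\bm y)\big)\qquad\text{and}\qquad\nabla F_0\big(\g(s\bm z_0+t\bm y)\big)\cdot\g\bm w.$$
It is a homogeneous polynomial in the entries of $\g$. By \eqref{grad}, the two forms have the common zero $(1,t)$ when $\g=\g_\theta$ and $\theta=f_0(\bm z_0+t\bm y)$. These values of $\theta$ fill an interval. By analyticity, Zariski density and homogeneity, $\mathcal R$ vanishes identically.

This leads to a contradiction. The vectors $\bm a=\g\bm z_0$ and $\bm b=\g\bm y$ can be prescribed freely. Since $F_0$ is squarefree, the binary form $P(s,t)=F_0(s\bm a+t\bm b)$ has simple roots for general $\bm a$ and $\bm b$. There are two cases.
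\begin{itemize}
\item If $\bm w$ is independent of $\bm z_0$ and $\bm y$, then $\g\bm w$ can also be prescribed. Choose it outside the finitely many tangent hyperplanes of $F_0$ at the roots of $P$. Then $\mathcal R(\g)\ne0$.
\item If $\bm w=s_0\bm z_0+t_0\bm y$, require in addition that $P(s_0,t_0)\ne0$. The second form is $s_0\partial_sP+t_0\partial_tP$. At a simple root of $P$, the gradient of $P$ is orthogonal only to the multiples of that root. So again $\mathcal R(\g)\neq0$.\qedhere
\end{itemize}
\end{proof}

\section{Groups of Transvections}

Assume (B), and put $R=d(d+1)/2$, so that $n>R\ge3$. Let $\mathcal V$ be the complex variety of quadruples $(\bm x,\bm y,\bm v,\ell)$ with $\ell\neq0$ and $\ell(\bm y)=\ell(\bm v)=0$. It is a vector bundle over $\{\ell\ne0\}$, and hence irreducible. Write
$$P(s,t)=F(\bm x+t\bm y+s\bm v),\qquad\nabla F(\bm x+t\bm y+s\bm v)=\sum_{a+b\le d-1}s^at^b\,\bm w_{a,b}.$$
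Identify $\ell$ with its gradient, and consider three Zariski open conditions on $\mathcal V$:
\begin{itemize}
\item[(i)] the ternary form $F(r\bm x+t\bm y+s\bm v)$ is nonsingular;
\item[(ii)] $F(\bm v)F(\bm y)\ell(\bm x)\ne0$;
\item[(iii)] the $R$ vectors $\bm w_{a,b}$, together with $\ell$, are linearly independent.
\end{itemize}

Each condition can be met. This is clear for (ii), and is Bertini's theorem for (i). For (iii), take $(\bm x,\bm y,\bm v)$ general. By Lemma~\ref{rank} with $L=2$, the $\bm w_{a,b}$ span a space $\mathcal W$ of dimension $R$. By (i), the polynomials $\partial_sP$ and $\partial_tP$ are linearly independent. So the elements of $\mathcal W$ that annihilate both $\bm v$ and $\bm y$ form a space of dimension $R-2<n-2$. Hence some $\ell\notin\mathcal W$ annihilates $\bm v$ and $\bm y$.

The three conditions therefore define a dense open subset of $\mathcal V$. Its projection contains a dense Zariski open set of pairs $(\bm v,\ell)$ with $\ell(\bm v)=0$. This is the set referred to in Theorem~\ref{curves}. Fix a real pair in it. The real $(\bm x,\bm y)$ satisfying (i)--(iii) are then dense in $\R^n\times\ker\ell$.

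The form $F$ is irreducible and has nonsingular real zeros, so its real zeros are Zariski dense in $\{F=0\}$. One of them, say $\bm u$, thus satisfies $\ell(\bm u)\cdot(\bm v\cdot\nabla F(\bm u))\neq0$. For every $\theta_0$, a small multiple $\bm z_0$ of $\g_{\theta_0}^{-1}\bm u$ gives a regular point, because
$$\partial_\theta\Phi(\theta,\bm z)=\ell(\bm z)\cdot\big(\bm v\cdot\nabla F(\g_\theta\bm z)\big).$$

\begin{lem}
At such a regular point, $\rho_1(f_0)\ge R+1$.
\end{lem}

\begin{proof}
Take a real pair $(\bm x,\bm y)$ satisfying (i)--(iii), with $\bm x\in\mathcal U$. For small $t$, put $s=\ell(\bm x)f_0(\bm x+t\bm y)$. Since $\ell(\bm y)=0$, the point $(s,t)$ describes an arc of the curve $P=0$. By \eqref{grad}, the vector $\nabla f_0(\bm x+t\bm y)$ is a nonzero multiple of
\begin{equation}\label{cov}
\sum_{a+b\le d-1}s^at^b\,\bm w_{a,b}+\frac{s\,\partial_sP(s,t)}{\ell(\bm x)}\,\ell.
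\end{equation}

By (i) and (ii), $P$ is irreducible of degree $d$. A polynomial of degree at most $d$ that vanishes on the arc is therefore a constant multiple of $P$. Suppose that
$$\gamma\,s\,\partial_sP+Q=\gamma'P\qquad\text{with}\qquad\deg Q\le d-1.$$
The coefficient of $t^d$ gives $\gamma'F(\bm y)=0$. The coefficient of $s^d$ then gives $\gamma\,d\,F(\bm v)=0$. So $\gamma=\gamma'=0$ and $Q=0$.

The $R+1$ scalar functions in \eqref{cov} are thus linearly independent on the arc. By (iii), so are the $R+1$ vectors they multiply. The values of \eqref{cov} therefore span a space of dimension $R+1$.
\end{proof}

In both cases Proposition~\ref{reduction} now applies, and the proof of Theorem~\ref{curves} is complete.

\end{document}
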